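\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{theorem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[Automorphisms of the Weyl skew field]
{A discriminant criterion and \\ the automorphism group of the Weyl skew field}
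\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Over an algebraically closed field of characteristic zero, the automorphism
group of the first Weyl skew field is generated by the inner automorphisms, the
triangular automorphisms and the Fourier transform. We prove this, and we compute
the outer automorphism group of the skew field of differential operators on any
curve of positive genus.
\end{abstract}

\maketitle

\section*{Introduction}

Let $k$ be an algebraically closed field of characteristic zero. Two classical
theorems describe the symmetries of the plane. By Jung's theorem \cite{Ju}, the
automorphisms of $k[x,y]$ are generated by affine and triangular maps. By the
theorem of Noether and Castelnuovo, the automorphisms of $k(x,y)$ are generated by
projective linear maps and maps that preserve the subfield $k(x)$. In 1968 Dixmier
\cite{Di} proved the analogue of the first theorem for the Weyl algebra
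$A_1=k\langle x,\partial\rangle/(\partial x-x\partial-1)$. The analogue of the
second concerns the \emph{Weyl skew field} $D_1$, the quotient division ring of
$A_1$. As far as we know, no set of generators of $\Aut(D_1)$ has been found. We
give one in this paper.

The closest earlier results are the following. Alev and Dumas \cite{AD} computed
the invariants of $D_1$ under finite subgroups of $\Aut(A_1)$. Artamonov and Cohn
\cite{AC} described the automorphisms of the quantum analogue $k_q(x,y)$, but only
up to conjugation by formal Laurent series, which need not lie in the skew field;
see also \cite{Fr}. Presotto and Van den Bergh \cite{PV} and Rains \cite{Ra}
constructed noncommutative Cremona transformations. The difficulty left by such
constructions is to show that an abstract automorphism of a skew field comes from
them.

Our approach resembles the method of Ceken, Palmieri, Wang and Zhang
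\cite{CPWZ1,CPWZ2}, which has two steps. One first shows that a discriminant is
unchanged by automorphisms; in \cite{CPWZ2} this is done for the discriminant of a
pair of subsets. One then shows that an automorphism of large degree would make the
degree of the discriminant too large. Their discriminant is the determinant of a
trace form over the center, and is not available for $D_1$, whose center is $k$. Our
proof has two similar steps, with an invariant which is defined over a maximal
subfield and records the poles of a resultant.

Let $C$ be a smooth connected projective curve of genus $g$, with function field
$F$. Choose $x\in F\setminus k$, put $\partial=d/dx$, and let $D(C)$ be the quotient
division ring of $F[\partial]$. Thus $D(\PP^1)=D_1$. An automorphism of $D(C)$ is
\emph{triangular} if it maps $F$ onto $F$. To every automorphism $\phi$ we attach a
linear differential equation on $C$ that depends on a parameter. Its rank $r(\phi)$
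is the \emph{degree} of $\phi$, and it is zero exactly when $\phi$ is triangular up
to an inner automorphism. To two automorphisms $\psi,\phi$ of positive degree we
attach a divisor $d(\psi,\phi)$, their \emph{discriminant}. The definitions are in
Sections \ref{sec1} and \ref{sec2}.

\begin{maintheorem}[Theorem \ref{thm3.3}]\label{main1}
Let $\psi$ and $\phi$ be automorphisms of $D(C)$ of positive degree.
\begin{enumerate}
\item The divisor $d(\psi,\phi)$ is effective and nonzero.
\item The number $\deg d(\psi,\phi)-(2-2g)\,r(\psi)\,r(\phi)$ equals either $0$ or
$r(\psi^{-1}\phi)$.
\item In particular, $\deg d(\phi,\phi)=(2-2g)\,r(\phi)^2$.
\end{enumerate}
\end{maintheorem}

The main application is a Noether--Castelnuovo theorem for the Weyl skew field.

\begin{maintheorem}[Theorem \ref{thm4.4}]\label{main2}
The group $\Aut(D_1)$ is generated by the following.
\begin{enumerate}
\item The inner automorphisms.
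\item The triangular automorphisms
\[
x\mapsto w,\qquad \partial\mapsto \Big(\frac{dw}{dx}\Big)^{-1}\partial+a,
\]
where $w$ is a fractional linear transformation of $x$ and $a\in k(x)$.
\item The Fourier transform $\cF\colon x\mapsto\partial,\ \partial\mapsto -x$.
\end{enumerate}
\end{maintheorem}

We call the elements of the group with these generators \emph{tame}. In positive
genus the discriminant leaves no room for an automorphism of positive degree.

\begin{maintheorem}[Theorem \ref{thm3.4}]\label{main3}
If $g\geq1$, then every automorphism of $D(C)$ is the product of an inner
automorphism and a triangular one, and
\[
\Out(D(C))\cong\big(\Omega^1_{F/k}/d\log F^\times\big)\rtimes\Aut(F).
\]
\end{maintheorem}

Several ingredients are borrowed. The local terms of our discriminant are those of
the index of rigidity, whose invariance under the Fourier transform is due to Katz
\cite{Ka2} and to Bloch and Esnault \cite{BE}. The descent in Section \ref{sec4}
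adapts Katz's algorithm \cite{Ka2}, as extended to irregular connections by Deligne
and Arinkin \cite{Ar}. In particular, the division into two kinds of steps and the
estimate in Lemma \ref{lem4.1}(2) follow \cite{Ar}. For the geometric view of such
algorithms, see \cite{Ko,Ra}. The self-duality of the diagonal bimodule of a skew
field has been used in \cite{YZ,LT}. What is new is Theorem \ref{main1}, which
applies to an arbitrary automorphism, and a form of the descent that simplifies a
whole family of equations by transformations independent of the parameter.

Section \ref{sec1} defines the discriminant of two connections and lists the
results that we quote. Section \ref{sec2} defines the degree of an automorphism.
Theorems \ref{main1} and \ref{main3} are proved in Section \ref{sec3}, and Theorem
\ref{main2} in Section \ref{sec4}.

\section{The discriminant of a pair of connections}\label{sec1}

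We keep the notation $k,C,g,F,x,\partial$. If $C=\PP^1$, then $x$ is the standard
coordinate. Automorphisms are $k$-linear, and tensor products of rings are over $k$.

Let $K\supset k$ be a field. A \emph{connection over $K$} is a
$K(C)[\partial]$-module of finite dimension over $K(C)$. This dimension is its rank.
A \emph{formal connection over $K$} is defined in the same way, using $K((z))$ and
$d/dz$. A connection $E$ has a completion $E_a$ at each $a\in C(K)$. At points of
$C(k)$ we always take the local parameter $z$ in $F$. The symbol $\Hom$ denotes
horizontal homomorphisms. The next lemma is the theorem of Turrittin and Levelt
\cite[Chapter 3]{vPS}.

\begin{lemma}\label{lem1.1}
Let $V$ be a formal connection of rank $n$ over an algebraically closed field $K$.
\begin{enumerate}
\item For some $m$, the module $V\otimes K((z^{1/m}))$ has a basis in which the
matrix of $z\,d/dz$ is block diagonal with blocks $z\frac{dq}{dz}\,I+C_q$. Here the
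$q\in z^{-1/m}K[z^{-1/m}]$ are distinct, $C_q$ has entries in $K$, and no two
eigenvalues of $C_q$ differ by a nonzero element of $\frac1m\Z$. The $q$, repeated
according to the sizes of the blocks, are the \emph{exponential factors} of $V$.
\item If $V$ is irreducible, then its exponential factors are distinct and form one
orbit under the substitutions $z^{1/n}\mapsto\zeta z^{1/n}$ with $\zeta^n=1$.
\item The exponential factors and composition factors of $V$ are unchanged by
extension of $K$.
\end{enumerate}
\end{lemma}

A formal connection of rank one is determined by the polar part of its connection
form, that is, by its exponential factor and its residue. The residue matters only
modulo $\Z$. We write $\deg q$ for the degree of $q$ in $z^{-1}$, with $\deg0=0$,
and we call $q$ \emph{constant} if its coefficients lie in $k$.

\begin{definition}\label{def1.2}
Let $K$ be algebraically closed.
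\begin{enumerate}
\item For formal connections $V$ and $W$ with exponential factors $p_i$ and $q_j$,
put
\[
\delta(V,W)=\sum_{i,j}\big(1+\deg(p_i-q_j)\big)-\dim_K\Hom(V,W).
\]
Write $\delta(W)$ for this number when $V$ is trivial of rank one.
\item The \emph{discriminant} of a pair of connections $E,E'$ is the divisor
\[
d(E,E')=\sum_{a\in C(K)}\delta(E_a,E'_a)\,[a].
\]
\item A point $a$ is \emph{singular} for $E$ if $\delta(E_a)>0$.
\end{enumerate}
\end{definition}

If $p_i\neq q_j$ for all $i$ and $j$, then $\delta(V,W)$ is the order of the pole of
the resultant $\prod_{i,j}(dp_i-dq_j)$. In general
$\delta(V,W)=\delta(V^\vee\otimes W)$ is a non-negative integer, and it is zero
exactly when $V^\vee\otimes W$ is trivial. If $V_1,V_2,\dots$ are the composition
factors of $V$, then left exactness of $\Hom$ gives
\begin{equation}\label{eq1.2.1}
\delta(V,W)\geq\sum_i\delta(V_i,W).
\end{equation}

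We need three standard facts about algebraic $\cD$-modules on smooth varieties; see
\cite[Chapters VI and VII]{Bo} or \cite[Chapters 2 and 3]{HTT}.

\begin{lemma}\label{lem1.3}
\begin{enumerate}
\item Holonomic modules have finite length. The duality $\DD$ is an exact
contravariant involution on them. It commutes with localization and with external
tensor products, and it sends an integrable connection to the dual connection.
\item Let $\cE$ be an integrable connection over the function field of $Z$, viewed
as a constant sheaf on $Z$. Every coherent $\cD_Z$-submodule of $\cE$ is holonomic.
There is a smallest quasi-coherent $\cD_Z$-submodule $\cJ(\cE)$ that spans $\cE$,
called the minimal extension. It is holonomic, it is compatible with restriction to
open sets, and $\DD\cJ(\cE)\cong\cJ(\cE^\vee)$.
\item Direct image under a projective morphism preserves holonomicity and commutes
with $\DD$.
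\end{enumerate}
\end{lemma}

For connections $E,E'$ over $K$, let $h(E,E')$ be the dimension of the first de Rham
cohomology of $\cJ(E^\vee\otimes E')$ on the curve $C_K$. This number is unchanged
by extension of $K$. Part (1) below is Deligne's index formula for the minimal
extension \cite[Section 2.9]{Ka1}, and part (2) follows from it at once.

\begin{lemma}\label{lem1.4}
Let $E$ and $E'$ be connections of ranks $r$ and $r'$ over an algebraically closed
field.
\begin{enumerate}
\item $\deg d(E,E')=(2-2g)rr'+h(E,E')-\dim\Hom(E,E')-\dim\Hom(E',E)$.
\item If $g=0$, both connections are irreducible, and $\deg d(E,E')<2rr'$, then
$E\cong E'$.
\end{enumerate}
\end{lemma}

\section{The degree of an automorphism}\label{sec2}

Put $R=F[\partial]$ and $D=D(C)$. The ring $R$ is a simple principal ideal domain on
both sides. The embedding $D\subset F((\partial^{-1}))$ gives every nonzero element
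of $D$ an \emph{order} in $\Z$ and a leading coefficient in $F$. Under
multiplication, orders add and leading coefficients multiply.

\begin{lemma}\label{lem2.1}
The centralizer in $D$ of any $a\in F\setminus k$ is $F$.
\end{lemma}

\begin{proof}
Suppose that $u\neq0$ commutes with $a$, and has order $n$ and leading coefficient
$u_n$. The coefficient of $\partial^{n-1}$ in $[u,a]$ is $nu_n\,da/dx$, so $n=0$.
The element $u-u_0$ also commutes with $a$. It cannot have negative order, so it is
zero.
\end{proof}

By this lemma, an automorphism that fixes $F$ pointwise has the form
$\partial\mapsto\partial+a$ with $a\in F$. We identify it with the form $a\,dx$.
Every $\sigma\in\Aut(F)$ extends to $D$ by
$\partial\mapsto(d\sigma(x)/dx)^{-1}\partial$. Hence the triangular automorphisms
form the group $\Omega^1_{F/k}\rtimes\Aut(F)$. For $C=\PP^1$ they are those in
Theorem \ref{main2}(2).

Let $K$ be a second copy of $F$, and let $c\in K$ be the copy of $x$. Put
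$\cO=F\otimes K$ and $\cR=F[\partial_x]\otimes K[\partial_c]\cong R\otimes R$. The
ring $\cR$ is a localization of the ring of differential operators on an affine open
subset of $C\times C$. An $\cR$-module is \emph{holonomic} if it is the localization
of a holonomic module. The \emph{rank} of an $\cR$-module is its rank over the domain
$\cO$.

The anti-automorphism of $R$ that fixes $F$ and negates $\partial$ turns
$R$-bimodules into left $\cR$-modules. For $\psi,\phi\in\Aut(D)$, let
$D_{\psi,\phi}$ denote $D$ with $R$ acting on the left through $\psi$ and on the
right through $\phi$. Write $D_\phi=D_{\id,\phi}$. Thus, for $u\in D_\phi$,
\[
x\cdot u=xu,\qquad \partial_x\cdot u=\partial u,\qquad
c\cdot u=u\,\phi(x),\qquad \partial_c\cdot u=-u\,\phi(\partial).
\]
The map $\psi^{-1}$ is an isomorphism $D_{\psi,\phi}\to D_{\psi^{-1}\phi}$.

\begin{lemma}\label{lem2.2}
Let $\phi\in\Aut(D)$.
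\begin{enumerate}
\item The module $D_\phi$ has a smallest nonzero $R\otimes K$-submodule $P_\phi$,
and $P_\phi$ has finite rank over $\cO$.
\item The quotient $D_\phi/P_\phi$ is a torsion left $R$-module.
\item $P_\phi$ is an $\cR$-submodule of $D_\phi$.
\item $P_\phi$ remains simple over $R\otimes K'$ after any field extension
$K\subset K'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) and (2). Write $\phi(x)=b^{-1}a$ with $a,b\in R$. The $R\otimes K$-submodule
generated by $1$ is a proper cyclic quotient of $R\otimes K$, since
$b\otimes c-a\otimes1$ kills $1$. It is therefore a localized holonomic module on
the curve $C_K$, and it has finite length and finite rank. Let $P_\phi$ be a simple
submodule of it. By the Ore condition, any two nonzero left $R$-submodules of $D$
meet. Both assertions follow.

(3) We have $[\partial_c,K]\subset K$, so $\partial_c$ induces an
$R\otimes K$-linear map $P_\phi\to D_\phi/P_\phi$. This map is not injective,
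because its source is torsion-free over $R$ and its target is torsion. As $P_\phi$
is simple, the map is zero.

(4) An $R$-linear endomorphism of $P_\phi$ is right multiplication by some $u\in D$.
If it is $K$-linear, then $u$ centralizes $\phi(F)$, so $u\in\phi(F)$ by Lemma
\ref{lem2.1}. Thus the endomorphism ring of $P_\phi$ is $K$, and the assertion
follows from the density theorem.
\end{proof}

\begin{definition}\label{def2.3}
Put $L_\phi=P_\phi\otimes_{\cO}K(C)$. This is a connection over $K$, with an
additional operator $\partial_c$ that commutes with $\partial_x$. Its rank $r(\phi)$
is the \emph{degree} of $\phi$.
\end{definition}

Suppose that $r(\phi)>0$. Then $P_\phi$ is torsion-free over $\cO$, and it is the
smallest nonzero $R\otimes K$-submodule of $L_\phi$. It is holonomic by Lemma
\ref{lem1.3}(2). The connection $L_\phi$ is irreducible over every extension of $K$
by Lemma \ref{lem2.2}(4). We use the same symbol $L_\phi$ after extending the field.

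\begin{lemma}\label{lem2.4}
The following are equivalent.
\begin{enumerate}
\item $r(\phi)=0$.
\item $D_\phi$ contains a nonzero $\cO$-torsion element.
\item $\phi$ is the product of an inner automorphism and a triangular one.
\end{enumerate}
\end{lemma}

\begin{proof}
The $\cO$-torsion elements form an $\cR$-submodule, which contains $P_\phi$ if it is
nonzero. So (1) and (2) are equivalent. If $u\phi(F)u^{-1}=F$, then $u\phi(x)=au$
for some $a\in F$, and $u$ is a torsion element. So (3) implies (2).

Assume (2), and let $u_0\neq0$ be a torsion element. Then $W=\cO\cdot u_0$ is a
finite-dimensional left $F$-space, so only finitely many orders occur in $W$. Let
$b\in\phi(F)^\times$. Since $Wb=W$, the order of $b$ is zero. Let $b_0$ be its
leading coefficient, and let $u\in W$ be a nonzero element of least order. Then
$ub-b_0u\in W$ must be zero, since otherwise it would have smaller order. Hence
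$u\phi(F)u^{-1}\subset F$. The left side is its own centralizer, so equality holds.
\end{proof}

The next lemma shows that the singularities of $L_\phi$ depend on the parameter.

\begin{lemma}\label{lem2.5}
Suppose that $r(\phi)>0$, and view $L=L_\phi$ over the algebraic closure
$\overline K$. Then either $L$ has a singular point outside $C(k)$, or $L$ has a
nonconstant exponential factor at some point of $C(k)$.
\end{lemma}

\begin{proof}
Suppose not. Let $\Sigma\subset C(k)$ be a finite nonempty set that contains the
singular points. The derivation $\partial_c$ extends to $\overline K$. On
$\overline K(C)$ it preserves the local ring of every point of $C(\overline K)$, so
it acts on every completion $L_a$. We first find a $\partial_c$-stable lattice
$\Lambda_a$ in each $L_a$.

For $a\notin\Sigma$, take the lattice spanned by the horizontal sections. For all
but finitely many $a$, this is the lattice spanned by a fixed basis of $L$.

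For $a\in\Sigma$, use the basis of Lemma \ref{lem1.1}(1). Let $G$ be the matrix of
$z\,d/dz$ and $B$ the matrix of $\partial_c$. The two operators commute, so
\[
z\frac{dB}{dz}+[G,B]=\partial_c(G).
\]
Since the exponential factors are constant, the right side is block diagonal with
blocks $\partial_c(C_q)$. A nonzero off-diagonal block of $B$, belonging to
$q\neq q'$, would give the left side a leading term that nothing cancels, namely
that of its product with $z\,d(q-q')/dz$. So $B$ is block diagonal. In the block of
$q$, the coefficient $B_i$ of $z^{i/m}$ satisfies $(i/m)B_i+[C_q,B_i]=0$ for
$i\neq0$, and hence is zero. Therefore $\partial_c$ preserves the
$\overline K[[z^{1/m}]]$-span of the basis. Let $\Lambda_a$ be the intersection of
this span with $L_a$.

Consider the elements of $L$ that lie in $z^{-N}\Lambda_a$ for $a\in\Sigma$ and in
$\Lambda_a$ for $a\notin\Sigma$. They are the global sections of a vector bundle on
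$C_{\overline K}$. So they form a finite-dimensional $\overline K$-space, which is
nonzero for large $N$. This space is stable under $\partial_c$.

It follows that the elements $u\in L$ for which the $\partial_c^iu$ span a
finite-dimensional $\overline K$-space form a nonzero
$R\otimes\overline K$-submodule. This submodule meets the simple module
$P_\phi\otimes_K\overline K$, and so contains it. Thus every $u\in P_\phi$ is killed
by a nonzero element of $K[\partial_c]$. This means that $ub=0$ for some nonzero
$b\in\phi(R)$, which is impossible for $u\neq0$ in a division ring.
\end{proof}

\begin{example}\label{ex2.6}
Let $C=\PP^1$. For $\eta\in k(x)$, let $M(\eta)$ be the connection of rank one with
a generator $e$ such that $\partial e=\eta e$. We use the same notation over larger
fields.
\begin{enumerate}
\item Let $a\in\PP^1(k)$, and put $z=x-a$, or $z=1/x$ if $a=\infty$. Let $w=1/z$ and
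$w'=dw/dx$. Let $\tau$ be the triangular automorphism $x\mapsto w$,
$\partial\mapsto(w')^{-1}(\partial-\eta)$, and put $\psi=\tau\cF$. Then
$\psi(x)=(w')^{-1}(\partial-\eta)$, so $\partial-\eta-cw'$ kills $1\in D_\psi$. The
cyclic $R\otimes K$-module with this relation is $\cO$, and it is simple because
$\cO$ has no proper nonzero $\partial$-stable ideal. Hence
\[
L_\psi\cong M^c,\qquad\text{where } M^t:=M(\eta+tw').
\]
\item Let $\lambda\in k\setminus\Z$ and $u=\partial-\eta$. Let $\tau_1$ and $\tau_2$
fix $x$ and send $\partial$ to $u$ and to $\partial+(\lambda+1)/x$, respectively.
Put $\psi=\tau_1\cF\tau_2\cF^{-1}$. Then $\psi(x)=x-(\lambda+1)u^{-1}$, so
$(x-c)u-\lambda$ kills $1\in D_\psi$. Up to the twist by $\tau_1$, the cyclic module
with this relation is a localization of the $A_1\otimes K$-module with the relation
$(x-c)\partial-\lambda$. That module is simple because $\lambda\notin\Z$. Hence
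\[
L_\psi\cong M^c,\qquad\text{where } M^t:=M\Big(\eta+\frac{\lambda}{x-t}\Big).
\]
\end{enumerate}
In both cases $\psi$ is tame and has degree one.
\end{example}

\section{The discriminant controls the degree}\label{sec3}

Let $K_1$ and $K_2$ be two copies of $K$, and let $c_1$ and $c_2$ be the copies of
$c$. Let $K_{12}$ be the field of fractions of $K_1\otimes K_2$, let $\KK$ be an
algebraic closure of it, and let $k_i$ be the algebraic closure of $K_i$ in $\KK$.
Then $k_1\cap k_2=k$.

For automorphisms $\psi,\phi$ of positive degree, view $L_\psi$ over $K_1$ and
$L_\phi$ over $K_2$, and extend both to $\KK$. Define
\[
d(\psi,\phi)=d(L_\psi,L_\phi),\qquad h(\psi,\phi)=h(L_\psi,L_\phi).
\]
The two parameters are independent even when $\psi=\phi$. We shall realize
$h(\psi,\phi)$ as the rank of a holonomic module that maps to $D_{\psi,\phi}$.

For a holonomic $\cR$-module $P$ we have $\DD P=\Ext^2_{\cR}(P,\cR)$. We regard
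$\DD P$ as an $R$-bimodule on which the second factor of $\cR$ acts from the left
and the first factor acts from the right. In particular, $u\partial=-\partial_xu$
for $u\in\DD P$.

\begin{lemma}\label{lem3.1}
If $r(\psi)>0$, then the bimodule $\DD P_\psi$ embeds in $D_{\psi,\id}$.
\end{lemma}

\begin{proof}
The bimodule $R$ is the direct image of the trivial connection under the diagonal
embedding, so $\DD R\cong R$ by Lemma \ref{lem1.3}(3). The ring
$D^e=D\otimes D^{\mathrm{op}}$ is an Ore localization of $R\otimes R^{\mathrm{op}}$,
and $\Ext$ of finitely generated modules commutes with this localization. Hence
$\Ext^2_{D^e}(D,D^e)\cong D$ as $D$-bimodules.

The ring $D^e$ is also an Ore localization of
$R\otimes\psi(R)^{\mathrm{op}}\cong\cR$, and the corresponding localization of
$P_\psi$ is $D\otimes_RP_\psi\otimes_{\psi(R)}D=D$. So the localization of
$\DD P_\psi$ is $\Ext^2_{D^e}(D,D^e)\cong D$. The localization map is therefore a
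nonzero map $\DD P_\psi\to D_{\psi,\id}$. It is injective because $\DD P_\psi$ is
simple.
\end{proof}

Let $U\subset C$ be a dense affine open set on which $x$ is regular and $dx$ does
not vanish. Let $\pi\colon C\times U\times U\to U\times U$ be the projection. The
space $\cE=L_\psi^\vee\otimes L_\phi$ over $K_{12}(C)$, with the operators
$\partial_x,\partial_{c_1},\partial_{c_2}$, is an integrable connection over the
function field of $C\times U\times U$. Take the first relative de Rham cohomology of
$\cJ(\cE)$, that is, the middle cohomology module of $\pi_+\cJ(\cE)$. Let
$N(\psi,\phi)$ be its localization to $K_1\otimes K_2$. This is a holonomic module
over $K_1[\partial_{c_1}]\otimes K_2[\partial_{c_2}]\cong\cR$.

\begin{lemma}\label{lem3.2}
Let $\psi$ and $\phi$ have positive degree.
\begin{enumerate}
\item The rank of $N(\psi,\phi)$ is $h(\psi,\phi)$.
\item There is an $\cR$-linear map $\theta\colon N(\psi,\phi)\to D_{\psi,\phi}$
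whose kernel is $\cO$-torsion.
\item After the two factors of $\cR$ are interchanged,
$\DD N(\psi,\phi)\cong N(\phi,\psi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\cJ'$ be the minimal extension of $\cE$ on the curve $C_{K_{12}}$, formed
with respect to $\partial_x$ alone. Each $\partial_{c_i}$ induces a map
$\cJ'\to\cE/\cJ'$ of $\cD$-modules on this curve. Its kernel spans $\cE$, so the map
is zero by minimality. Thus $\cJ'$ is stable under the $\partial_{c_i}$, and it is
the restriction of $\cJ(\cE)$ to the generic fiber of $\pi$. By flat base change,
$N(\psi,\phi)\otimes_{\cO}K_{12}=H^1_{\mathrm{dR}}(C_{K_{12}},\cJ')$.

(2) The simple module $\DD P_\psi$ has generic fiber $L_\psi^\vee$, and so embeds in
it. Hence $\DD P_\psi\otimes_FP_\phi$ embeds in $L_\psi^\vee\otimes_FL_\phi$, which
in turn embeds in $\cE$. The image is stable under all differential operators on
$U\times U\times U$, and it spans $\cE$. So it contains the sections of $\cJ(\cE)$
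over $U\times U\times U$. Restricting de Rham cohomology to this affine open set
gives an $\cR$-linear map
\[
N(\psi,\phi)\longrightarrow
\frac{\DD P_\psi\otimes_FP_\phi}{\partial_x(\DD P_\psi\otimes_FP_\phi)}
=\DD P_\psi\otimes_RP_\phi=:Q.
\]
The left $R$-module $P_\phi$ is torsion-free, hence flat. By Lemma \ref{lem3.1}, $Q$
embeds in $D\otimes_RP_\phi=D$, and this is an embedding of bimodules
$Q\subset D_{\psi,\phi}$. We have thus defined $\theta$.

The composite
\[
H^1_{\mathrm{dR}}(C_{K_{12}},\cJ')\longrightarrow Q\otimes_{\cO}K_{12}
\longrightarrow\cE/\partial_x\cE
\]
is induced by the inclusion $\cJ'\subset\cE$. The quotient $\cE/\cJ'$ is a sum of
$\cD$-modules supported at points, and such modules have no horizontal sections. By
the long exact sequence, the composite is injective. Hence $\ker\theta$ is torsion.

(3) This follows from Lemma \ref{lem1.3}, since
$\cE^\vee=L_\phi^\vee\otimes L_\psi$.
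\end{proof}

\begin{theorem}\label{thm3.3}
Let $\psi$ and $\phi$ have positive degree.
\begin{enumerate}
\item The divisor $d(\psi,\phi)$ is effective and nonzero.
\item $\deg d(\psi,\phi)=(2-2g)\,r(\psi)\,r(\phi)+h(\psi,\phi)$, and $h(\psi,\phi)$
equals either $0$ or $r(\psi^{-1}\phi)$.
\item $\deg d(\phi,\phi)=(2-2g)\,r(\phi)^2$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Apply Lemma \ref{lem2.5} to $L_\psi$, and recall that $k_1\cap k_2=k$. Either
some point is singular for $L_\psi$ and not for $L_\phi$, or at some point $L_\psi$
has an exponential factor that $L_\phi$ does not have. In both cases $\delta$ is
positive at that point.

(2) The same observation shows that the irreducible connections $L_\psi$ and
$L_\phi$ are not isomorphic over $\KK$. So the formula follows from Lemma
\ref{lem1.4}(1).

Suppose that $h(\psi,\phi)\neq0$. By Lemma \ref{lem3.2}(1,2), the image $I$ of
$\theta$ has rank $h(\psi,\phi)$. In particular $I\neq0$, so $I$ contains the
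smallest nonzero submodule $P$ of $D_{\psi,\phi}\cong D_{\psi^{-1}\phi}$. The rank
of $P$ is $r(\psi^{-1}\phi)$. It remains to show that $I=P$.

If $I\neq P$, then $I/P$ has a simple quotient $T$. By Lemma \ref{lem2.2}(2), $T$ is
torsion over the first factor of $\cR=R\otimes R$. So it contains a simple module
$S$ over that factor. This $S$ is an irreducible connection over $k$, so its
endomorphism ring is $k$. The sum of all copies of $S$ in $T$ is an $\cR$-submodule,
and hence is $T$. Therefore $T\cong S\otimes_kS'$, where $S'=\Hom_R(S,T)$ is a
simple module over the second factor. Thus $S'$ is also a connection over $k$.

Now $T$ is a quotient of $N(\psi,\phi)$. By Lemma \ref{lem3.2}(3), the module
$\DD T=S^\vee\otimes_k(S')^\vee$ is a submodule of $N(\phi,\psi)$. It is free over
$\cO$, so it embeds in $D_{\phi,\psi}$ by Lemma \ref{lem3.2}(2) for the pair
$(\phi,\psi)$. But $\DD T$ is torsion over each factor $R$, while $D_{\phi,\psi}$ is
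torsion-free over each factor. This contradiction shows that $I=P$.

(3) This follows from part (2), because $r(\id)=0$.
\end{proof}

\begin{theorem}\label{thm3.4}
If $g\geq1$, then every automorphism of $D$ is the product of an inner automorphism
and a triangular one, and
$\Out(D)\cong(\Omega^1_{F/k}/d\log F^\times)\rtimes\Aut(F)$.
\end{theorem}

\begin{proof}
If $r(\phi)>0$, then Theorem \ref{thm3.3}(1,3) gives
$0<\deg d(\phi,\phi)=(2-2g)r(\phi)^2$, which is impossible. So the first assertion
follows from Lemma \ref{lem2.4}.

Conjugation by $u\in D^\times$ preserves the order and the leading coefficient of
every element of $F^\times$. If it is triangular, then it fixes $F$ pointwise, so
$u\in F$ by Lemma \ref{lem2.1}. In that case
$u^{-1}\partial u=\partial+u^{-1}du/dx$. Hence the inner triangular automorphisms
form the subgroup $d\log F^\times$.
\end{proof}

\section{Automorphisms of the Weyl skew field}\label{sec4}

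From now on $C=\PP^1$. Given $\phi$ of positive degree, we use the equality
$\deg d(\phi,\phi)=2r(\phi)^2$ to find an automorphism $\psi$ from Example
\ref{ex2.6} such that $r(\psi^{-1}\phi)<r(\phi)$. We begin with a local estimate.

Let $W$ be a formal connection of rank $r$ over $k_2$, with exponential factors
$q_1,\dots,q_r$. Define
\begin{align*}
\mu(W)&=\min\{\delta(V,W)\mid V\text{ has rank one and is defined over }k\},\\
\nu(W)&=\min_{p\in z^{-1}k[z^{-1}]}\ \sum_{j=1}^r
\big(1+\max\{1,\deg(p-q_j)\}\big).
\end{align*}

\begin{lemma}\label{lem4.1}
Let $V$ be an irreducible formal connection of rank $n$ over $k_1$. Put
$\rho=\delta(V,W)/n$, computed over $\KK$.
\begin{enumerate}
\item If $n=1$, then $\mu(W)\leq\rho$.
\item If $n>1$, then $\rho\geq r$. If in addition $\rho<2r$, then
$\nu(W)\leq\rho+r$.
\item If the exponential factors of $V$ are not constant and $\rho\leq2r$, then
$\rho>r$ and $\nu(W)<\rho+r$.
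\end{enumerate}
\end{lemma}

\begin{proof}
Let $p_1,\dots,p_n$ be the exponential factors of $V$. Suppose first that
$p_1\in z^{-1}k[z^{-1}]$. Then $n=1$, and only (1) has to be proved. If
$\Hom(V,W)\neq0$, then $V$ is a composition factor of $W$. Its residue then lies in
$k_1\cap k_2=k$, so $V$ is defined over $k$. If $\Hom(V,W)=0$, then replacing the
residue of $V$ by $0$ does not increase $\delta(V,W)$. In either case
$\mu(W)\leq\rho$.

Otherwise, let $s>0$ be the largest degree of a term of $p_1$ that has a non-integral
degree or a coefficient outside $k$. The terms of higher degree add up to an element
$p\in z^{-1}k[z^{-1}]$. Tensoring $V$ and $W$ with a connection of rank one over $k$
does not change $\rho$, $\mu(W)$ or $\nu(W)$. So we may assume that $p=0$, and then
$\deg p_i=s$ for all $i$.

\emph{Case 1: $s\in\Z$.} The leading coefficient of $p_i$ is not in $k_2$. So
$\Hom(V,W)=0$ and $\deg(p_i-q_j)=\max\{s,\deg q_j\}$. Hence
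$\rho=\sum_j(1+\max\{s,\deg q_j\})$. This is at least $\mu(W)$, at least $\nu(W)$
and at least $2r$. All three parts follow.

\emph{Case 2: $s=l/m$ in lowest terms, with $m\geq2$.} Here $n\geq m$, so only (2)
and (3) have to be proved. Put
\[
w_j=\frac1n\sum_{i=1}^n\deg(p_i-q_j)-\epsilon_j,
\]
where $\epsilon_j=1/m^2$ if $q_j$ is one of the $p_i$, and $\epsilon_j=0$ otherwise.
The dimension of $\Hom(V,W)$ is at most the multiplicity of $V$ as a composition
factor of $W$. This multiplicity is at most $1/n$ times the number of $j$ with
$\epsilon_j\neq0$. Therefore
\begin{equation}\label{eq4.1.1}
\rho\geq r+\sum_jw_j,\qquad
\nu(W)\leq2r+\sum_j\max\{0,\deg q_j-1\}.
\end{equation}
If $\deg q_j\neq s$, then $w_j=\max\{s,\deg q_j\}$. Suppose that $\deg q_j=s$. The
leading coefficients of the $p_i$ take $m$ distinct values, each $n/m$ times. So
$\deg(p_i-q_j)=s$ for at least $n(1-1/m)$ values of $i$. It follows that, for every
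$j$,
\[
w_j\geq\beta:=s\Big(1-\frac1m\Big)-\frac1{m^2}=\frac{l(m-1)-1}{m^2}\geq0.
\]
In particular $\rho\geq r$.

If $\rho<2r$, then $\beta<1$, that is, $l(m-1)\leq m^2$. Since $l$ is prime to $m$,
this gives $l\leq m+1$. Hence $s-\beta=(l+1)/m^2\leq(m+2)/m^2\leq1$. So
$w_j\geq\max\{0,\deg q_j-1\}$ for all $j$, and (2) follows from \eqref{eq4.1.1}.

Under the hypotheses of (3), we have $p_i\neq q_j$ for all $i$ and $j$. So every
$\epsilon_j$ is zero and every $\deg(p_i-q_j)$ is positive. Hence
$w_j>s(1-1/m)>0$ for all $j$, and $\rho>r$. From $\rho\leq2r$ we get $s(1-1/m)<1$.
Then $s<2\leq m$, so $s(1-1/m)>s-1$. Thus $w_j>\max\{0,\deg q_j-1\}$ for all $j$,
and (3) follows from \eqref{eq4.1.1}.
\end{proof}

\begin{lemma}\label{lem4.2}
Suppose that $r=r(\phi)>0$. Then $\deg d(\psi,\phi)<3r$ for some automorphism $\psi$
from Example \ref{ex2.6}.
\end{lemma}

\begin{proof}
Let $L'$ and $L$ be the copies of $L_\phi$ over $k_1$ and $k_2$. For
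$a\in\PP^1(k)$, put $\mu_a=\mu(L_a)$ and $\nu_a=\nu(L_a)$, and let $\rho_a$ be the
minimum of $\delta(V,L_a)/\rk V$ over the composition factors $V$ of $L'_a$. For the
other points $a\in\PP^1(\KK)$, put $\mu_a=\rho_a=\delta(L_a)$. Then
\begin{equation}\label{eq4.2.1}
r\rho_a\leq\delta(L'_a,L_a)\qquad\text{for all }a\in\PP^1(\KK).
\end{equation}
For $a\in\PP^1(k)$ this follows from \eqref{eq1.2.1}. For the other points it holds
because $L'$ and $L$ have no common singular point outside $\PP^1(k)$. By Theorem
\ref{thm3.3}(3), $\sum_a\rho_a\leq2r$. We claim that one of the following holds.
\begin{enumerate}
\item[(i)] $\nu_a+\sum_{b\neq a}\mu_b<3r$ for some $a\in\PP^1(k)$.
\item[(ii)] $\sum_a\mu_a<2r$.
\end{enumerate}

Suppose first that $\sum_a\rho_a<2r$. If every $\rho_a$ with $a\in\PP^1(k)$ is
attained by a factor of rank one, then (ii) holds by Lemma \ref{lem4.1}(1).
Otherwise some $\rho_a$ is attained by a factor of higher rank. By Lemma
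\ref{lem4.1}(2), $\rho_a\geq r$ and $\nu_a\leq\rho_a+r$. For $b\neq a$ we then have
$\rho_b<r$, so $\mu_b\leq\rho_b$ by Lemma \ref{lem4.1}(1,2). Hence (i) holds.

Suppose next that $\sum_a\rho_a=2r$, so that \eqref{eq4.2.1} is an equality at every
point. Then $L'$ has no singular point outside $\PP^1(k)$, because at such a point
the left side would be zero and the right side positive. Moreover, for
$a\in\PP^1(k)$, every composition factor of $L'_a$ attains $\rho_a$. By Lemma
\ref{lem2.5}, there is a point $a\in\PP^1(k)$ where one of these factors has
nonconstant exponential factors. Lemma \ref{lem4.1}(3) gives $\rho_a>r$ and
$\nu_a<\rho_a+r$. As before, $\mu_b\leq\rho_b$ for $b\neq a$, and (i) holds. This
proves the claim.

Recall that finitely many polar parts at points of $\PP^1(k)$ are those of a form
$\eta\,dx$ with no other poles, provided that their residues add up to zero. At
every $b\in\PP^1(k)$ choose a polar part over $k$ that attains $\mu_b$, taking it to
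be zero if $b$ is not singular for $L$.

Assume (i). At $a$, use instead an exponential factor $p$ that attains $\nu_a$,
together with the residue that makes the sum of all residues zero. Let $\eta\,dx$ be
the resulting form, and let $\psi$ be as in Example \ref{ex2.6}(1). The exponential
factor of $L_\psi$ at $a$ is $p+c_1z^{-1}$, and $c_1\notin k_2$. So the coefficient
of $a$ in $d(\psi,\phi)$ is $\nu_a$. The coefficient of each $b\neq a$ is $\mu_b$.
Hence $\deg d(\psi,\phi)<3r$.

Assume (ii), and let $-\lambda$ be the sum of the chosen residues. Let $\eta\,dx$
have the chosen polar parts, except that its residue at $\infty$ is increased by
$\lambda$. If $\lambda\in\Z$, then $\deg d(M(\eta),L)=\sum_a\mu_a<2r$. This gives
$L\cong M(\eta)$ by Lemma \ref{lem1.4}(2), contrary to Lemma \ref{lem2.5}. So
$\lambda\notin\Z$, and we let $\psi$ be as in Example \ref{ex2.6}(2). The connection
$L_\psi$ has the chosen polar parts at all points of $\PP^1(k)$, including $\infty$.
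It has one more singular point $c_1$, with residue $\lambda$, and this point is not
singular for $L$. Hence $\deg d(\psi,\phi)=\sum_a\mu_a+r<3r$.
\end{proof}

The first alternative in Theorem \ref{thm3.3}(2) needs a separate argument.

\begin{lemma}\label{lem4.3}
Suppose that $r=r(\phi)>0$, and let $\psi$ be an automorphism from Example
\ref{ex2.6}. If $\deg d(\psi,\phi)=2r$, then $r(\psi^{-1}\phi)=0$.
\end{lemma}

\begin{proof}
Let $L$ be $L_\phi$ over $k_2$. We first find $\gamma\in k_2$ with
$\deg d(M^\gamma,L)<2r$.

In the case of Example \ref{ex2.6}(1), let $p$ be the exponential factor of
$M(\eta)$ at $a$, and let $q_1,\dots,q_r$ be those of $L$. The coefficient of $a$ in
$d(\psi,\phi)$ is $\sum_j(1+\max\{1,\deg(p-q_j)\})\geq2r$. So all other coefficients
vanish, and $\deg(p-q_j)\leq1$ for all $j$. Choose $\gamma$ to be the coefficient of
$z^{-1}$ in $q_1-p$. Then $\deg d(M^\gamma,L)<2r$.

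In the case of Example \ref{ex2.6}(2), the completion of $M^t$ at a point $b\neq t$
does not depend on $t$, up to isomorphism. Let $\delta_b$ be the value of $\delta$
on this completion and $L_b$. Let $i_b=\sum_j\deg(p-q_j)$, where $p$ and the $q_j$
are the exponential factors of $M(\eta)$ and $L$ at $b$. By Definition \ref{def1.2},
$\delta_b>0$ implies $\delta_b>i_b$. The point $c_1$ contributes $r$ to
$\deg d(\psi,\phi)$, so $\sum_b\delta_b=r$.

If $\delta_b=0$ for all $b\neq\infty$, then $i_\infty<\delta_\infty=r$. Hence
$\deg d(M(\eta),L)\leq r+i_\infty<2r$, and $L\cong M(\eta)$ by Lemma
\ref{lem1.4}(2). This contradicts Lemma \ref{lem2.5}. So $\delta_\gamma>0$ for some
finite point $\gamma$, which necessarily lies in $k_2$. The coefficient of $\gamma$
in $d(M^\gamma,L)$ is at most $r+i_\gamma<r+\delta_\gamma$. Therefore
$\deg d(M^\gamma,L)<r+\sum_b\delta_b=2r$.

In both cases $L\cong M^\gamma$ by Lemma \ref{lem1.4}(2), and $\gamma\notin k$ by
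Lemma \ref{lem2.5}. The isomorphism class of $M^\gamma$ then determines $\gamma$,
through the exponential factor at $a$ or through the unique singular point outside
$\PP^1(k)$. Since $L$ is defined over $K_2$, the element $\gamma$ is fixed by the
Galois group. So $\gamma=f(c_2)$ for a nonconstant rational function $f$. Horizontal
homomorphisms commute with extension of constants, so $L_\phi\cong M^\gamma$ already
over $K_2$.

Embed $K_1$ in $K_2$ by $c_1\mapsto\gamma$. Then $P_\psi\otimes_{K_1}K_2$ is an
$R\otimes K_2$-submodule of $M^\gamma\cong L_\phi$. It is simple by Lemma
\ref{lem2.2}(4), so it equals $P_\phi$. We obtain a nonzero $R$-linear map
$P_\psi\to P_\phi$ that carries the action of $c_1$ to that of $f(c_2)$. This map is
right multiplication by some $u\in D^\times$, and so
\[
\psi(x)\,u=u\,f(\phi(x)).
\]
Thus $u$ is an $\cO$-torsion element of $D_{\psi,\phi}\cong D_{\psi^{-1}\phi}$. The
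assertion follows from Lemma \ref{lem2.4}.
\end{proof}

\begin{theorem}\label{thm4.4}
Every automorphism $\phi$ of $D_1$ is tame. More precisely,
\[
\phi=\psi_1\cdots\psi_s\,\tau\,\iota,
\]
where $s\leq r(\phi)$, each $\psi_i$ is an automorphism from Example \ref{ex2.6},
$\tau$ is triangular and $\iota$ is inner.
\end{theorem}

\begin{proof}
We use induction on $r=r(\phi)$. The case $r=0$ is Lemma \ref{lem2.4}. If $r>0$,
choose $\psi$ by Lemma \ref{lem4.2}. Since $r(\psi)=1$, Theorem \ref{thm3.3}(2)
gives
\[
h(\psi,\phi)=\deg d(\psi,\phi)-2r<r.
\]
If $h(\psi,\phi)\neq0$, then $r(\psi^{-1}\phi)=h(\psi,\phi)$ by the same theorem. If
$h(\psi,\phi)=0$, then $r(\psi^{-1}\phi)=0$ by Lemma \ref{lem4.3}. In either case
$r(\psi^{-1}\phi)<r$, and the induction hypothesis applies to $\psi^{-1}\phi$.
\end{proof}

\end{document}
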